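# $p$-adic étale cohomology of the Drinfeld tower in regular weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $p$-adic étale cohomology of the Drinfeld tower for $\mathrm{GL}_n(K)$, for every $n$, every $p$-adic field $K$ and every level, with coefficients in an algebraic local system. In regular weight, we prove that it vanishes below the middle degree. In the middle degree, we compute the multiplicities of semistable Galois representations in terms of a filtered $(\varphi,N)$-module of bounded Hyodo–Kato classes. The proof uses no integral model of the coverings. It rests on a Kodaira vanishing theorem for bounded cohomology, obtained from the growth of the Gross–Hopkins periods on the Lubin–Tate space.

**Contents.** 1. Introduction. 2. The two towers and their local systems. 3. Generalities on bounded cohomology. 4. A vanishing theorem on the Lubin–Tate tower. 5. Bounded cohomology of homogeneous vector bundles. 6. Relation with Hyodo–Kato cohomology. 7. Étale cohomology below the middle degree. 8. Galois representations in the middle degree.

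## 1. Introduction

Let $K$ be a finite extension of $\mathbf Q_p$ and let $n=d+1\ge 2$. The $\ell$-adic cohomology of the Lubin–Tate and Drinfeld towers of dimension $d$ realizes the local Langlands and Jacquet–Langlands correspondences. In [J1, J2], Junger computes the supercuspidal de Rham cohomology of the first covering of each tower. He presents this as a first step towards the other $p$-adic cohomologies of the towers, where a $p$-adic Langlands correspondence is expected to appear. This article treats $p$-adic étale cohomology.

For $d=1$ and $K=\mathbf Q_p$, this expectation is a theorem of Colmez, Dospinescu and Nizioł [CDN1], extended to algebraic coefficients by Vanhaecke [Va]. For $d\geq2$, the étale cohomology of the base of the Drinfeld tower is known [CDN2, CDN3]. The compactly supported de Rham and Hyodo–Kato cohomologies of the two towers are known to agree [DRC, DN]. Comparison theorems also describe the rational *pro-étale* cohomology of the coverings [Bo]. Unitary Banach representations, however, should come from *étale* cohomology. To our knowledge, this had not been determined for any non-trivial covering in dimension $d\ge2$.

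We introduce the objects in our statements. Let $D$ be the division algebra of invariant $1/n$ over $K$, and let $G^0=\{g\in \mathrm{GL}_n(K):|\det g|=1\}$. Let $\Omega$ be Drinfeld's symmetric space over $\breve K$, and let $X\to\Omega$ be any finite level of the Drinfeld tower. An algebraic representation $W$ of $D^\times$, viewed as a group over $\mathbf Q_p$, defines a local system $\mathbb W$ on $X$. An $\mathcal O_D^\times$-stable lattice in $W$ defines a lattice $\mathbb W^\circ$. With $C$ the completed algebraic closure of $K$, put
$$H^i_{\text{ét}}(X_C,\mathbb W)=H^i(X_C,\mathbb W^\circ)[1/p].$$

Over $\overline{\mathbf Q}_p$, the group $D^\times$ is a product of copies of $\mathrm{GL}_n$. Let $s(W)$ be the largest number of equal coordinates in a highest weight of the restriction of $W$ to one of these copies. We call $W$ *regular* if $s(W)=1$.

**Theorem A.** *We have $H^i_{\text{ét}}(X_C,\mathbb W)=0$ for $i<n-s(W)$. In particular, if $W$ is regular, the cohomology vanishes below the middle degree $d$.*

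It follows that a single local cohomology group contains all the cohomology, in weight $W$, of the varieties uniformized by $X$.

**Corollary B.** *Let $W$ be regular and let $\Gamma\subset G^0$ be discrete, cocompact and torsion-free. Then $H^i_{\text{ét}}(\Gamma\backslash X_C,\mathbb W)=0$ for $i\ne d$, and*
$$H^d_{\text{ét}}(\Gamma\backslash X_C,\mathbb W)=H^d_{\text{ét}}(X_C,\mathbb W)^\Gamma\neq0 .$$

Let $F=\breve{\mathbf Q}_p$. The local system $\mathbb W$ is de Rham. Its filtered connection is $\mathcal E=\breve W\otimes_F\mathcal O_X$, for an isocrystal $\breve W$ with an algebraic action of $G^0$ (§2). We write $H^*_b$ for cohomology computed with uniformly bounded Čech cochains (§3).

**Theorem C.** *Let $W$ be regular. There is an $F$-Banach space $\mathbf D$, with operators $\varphi$ and $N$, such that the following holds for every sufficiently large finite extension $L$ of $\breve K$.*

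1. *We have $\mathbf D\otimes_FL=H^d_b(X_L,\mathrm{DR}(\mathcal E))$. In particular, this space carries a Hodge filtration.*
2. *For every semistable representation $V$ of $\mathcal G_L=\mathrm{Gal}(\overline L/L)$,*
$$\mathrm{Hom}_{\mathcal G_L}\big(V,H^d_{\text{ét}}(X_C,\mathbb W)\big)\cong \mathrm{Hom}_{\varphi,N,\mathrm{Fil}}\big(D_{\rm st}(V),\mathbf D\big).$$
3. *Let $e\in\mathbf Q_p[\mathrm{Gal}(X/\Omega)]$ be an idempotent such that $eH^i_{\rm dR}(X_C)=0$ for $i\neq d$. Let $\pi$ be the smooth representation of $G^0$ dual to $eH^d_{\rm HK}(X_C)$. Then $e\mathbf D$ is the continuous dual of the universal unitary completion of $\pi\otimes_F\breve W^\vee$.*

By [J2], point 3 applies to the first covering and the projector onto the primitive characters of $\mathbf F_{q^n}^\times$, where $\mathbf F_q$ is the residue field of $K$. In that case $\pi$ is supercuspidal of depth zero. Thus, as in dimension one, the Hodge filtration of a Galois representation cuts its multiplicity space out of copies of the dual of a unitary completion of a locally algebraic representation.

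Let us outline the proof. An étale class is subject to a boundedness condition at infinity. The resulting groups are infinite-dimensional, so the dimension counts of $p$-adic Hodge theory are unavailable. We replace them with a vanishing theorem. Let $\omega=\mathcal O(-1)$ be the tautological line bundle on $\Omega$.

**Theorem D.** *For every $W$, every $r\ge1$ and every $i<d$, we have $H^i_b(X_C,\mathbb W\otimes\omega^{-r}\otimes\widehat{\mathcal O})=0$.*

We prove this on the Lubin–Tate side. There $\omega$ is trivial, and a bounded section of $\omega^{-r}$ is a function that decays at the boundary like the $r$-th power of the inverse of the periods. The sheaf of such functions has a filtration whose graded pieces compute compactly supported cohomology of Stein spaces, and the latter vanishes below degree $d$.

By Kostant's theorem, Theorem D gives a vanishing theorem for all homogeneous vector bundles (Theorem 5.2), hence for bounded Hodge–Tate and de Rham cohomology. The first controls the cohomology of the period sheaves at the point $\infty$ of the Fargues–Fontaine curve. The second controls it away from $\infty$. Theorems A and C follow.

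Several ideas come from elsewhere. Almost Kodaira vanishing for $\mathcal O^+/p$ on projective varieties, and its link with Artin vanishing, are due to Bhatt (see [Bh] and [LP, §2]). Obtaining vanishing in regular weight by twisting an adjacent weight is the method of Lan and Suh [LS]. The closest work we know is that of Lan and Pan [LP], who combine these ideas for the completed cohomology of Shimura varieties. Bounded cohomology on $X$ amounts to cohomology of $\Gamma\backslash X$ with coefficients in $\ell^\infty(\Gamma)$, whose monodromy is not profinite, so we need a different proof of the Kodaira theorem. It is inspired by the weighted estimates of Andreotti and Vesentini in complex analysis.

*Remark.* Theorem A says nothing for constant coefficients, and indeed $H^i_{\text{ét}}(\Omega_C,\mathbf Q_p)\neq0$ for $0\le i\le d$ [CDN2]. We have not been able to decide whether the supercuspidal part with constant coefficients vanishes below degree $d$. We do not study the cohomology of $X_C$ in degrees above $d$, or the admissibility of the multiplicity spaces.

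### Conventions

The field $L$ is always a finite extension of $\breve K$ containing the conjugates of $K$. The word "almost" refers to the maximal ideal of $\mathcal O_C$. Local systems and period sheaves live on the quasi-pro-étale site.

For a compact interval $I$ with rational endpoints, $B_I$ is the ring of functions on the corresponding Fargues–Fontaine annulus [FF], and $\mathbb B_I$ is its sheaf version. Put $B=\varprojlim B_I$ and $R_I=B_I[1/t][\log[p^\flat]]$. The ring $R_I$ carries a monodromy operator $N$.

We use three known results.

**Theorem 1.1.**

1. [Ma, Theorems 1.2.4–1.2.6 and 1.2.8] *Let $U$ be smooth and partially proper of pure dimension $d$ over $C$, and let $J$ be an injective $\mathcal O_C/p$-module. There is an almost isomorphism, compatible with open immersions,*
$$\mathrm{Hom}\big(H^i_c(U,\mathcal O^+/p),J\big)\cong H^{2d-i}(U,\mathcal O^+/p\otimes J).$$
2. [Za, §7.1] *If $U$ is affinoid of dimension $d$ over $C$, then $H^i_{\text{ét}}(U,\mathcal O^+/p)$ is almost zero for $i>d$.*

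**Theorem 1.2** ([Sc, Corollary 6.13, Proposition 6.16, §7]). *Let $U$ be a smooth affinoid over $L$, and let $\mathbb W$ be a de Rham local system on $U$ with filtered connection $\mathcal E$. For $a<b$, the maps*
$$\mathbb W\otimes\mathbb B_{\rm dR}\longrightarrow \mathrm{DR}(\mathcal E)\otimes\mathcal O\mathbb B_{\rm dR}\longleftarrow \mathrm{DR}(\mathcal E)\widehat\otimes_LB_{\rm dR}$$
*induce isomorphisms on $R\Gamma(U_C,\mathrm{Fil}^a/\mathrm{Fil}^b)$. For $b=a+1$ they are $\mathcal O_U$-linear, and the same holds after tensoring with a vector bundle.*

**Theorem 1.3** ([CN1, §5], [CN2, §4], [Bo, Theorem 1.4, §4, Remark 6.13]). *Let $U^\dagger$ be a smooth dagger affinoid over $L$. The complex $R\Gamma_{\rm HK}(U_C^\dagger)$ has finite-dimensional total cohomology over $F$. It carries a bijective Frobenius, a monodromy operator and a smooth action of $\mathcal G_L$. There are functorial isomorphisms*
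$$R\Gamma_{\rm HK}(U_C^\dagger)\otimes_FC\cong R\Gamma_{\rm dR}(U^\dagger)\otimes_LC\cong R\Gamma_{\rm dR}(U_C^\dagger),$$
$$\big(R\Gamma_{\rm HK}(U_C^\dagger)\otimes_FR_I\big)^{N=0}\cong R\Gamma(U_C^\dagger,\mathbb B_I[1/t]).$$
*They are $\mathcal G_L$-equivariant. The last one is compatible with $\varphi$ and with restriction in $I$. Over $B_{\rm dR}$, they are compatible with the maps of Theorem 1.2.*

Here $N=0$ is taken in the derived sense, and the cohomology of $U^\dagger$ is the colimit over its strict neighbourhoods.

## 2. The two towers and their local systems

Let $(\mathrm{LT}^k)_k$ be the height zero component of the Lubin–Tate tower over $\breve K$. Its base $\mathrm{LT}^0$ is an open ball of dimension $d$. Its perfectoid limit $M$ carries an action of $G^0\times\mathcal O_D^\times$. Let $\mathcal H$ be the universal formal module, and put $\mathcal L=\mathrm{Lie}\,\mathcal H\otimes\widehat{\mathcal O}$.

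We view $\Omega$ as the space of lines in $K^n\otimes\mathcal O$ that lie in no $K$-rational hyperplane. It carries the exact sequence
$$0\to\omega\to K^n\otimes\mathcal O\to\mathcal Q\to0 .$$

**Theorem 2.1** ([GH], [FGL], [SW1, §7]).

1. *There is a $G^0$-equivariant $\mathcal O_D^\times$-torsor $M\to\Omega$. Its finite quotients form the Drinfeld tower.*
2. *There are an $n$-dimensional representation $S$ of $D^\times$ over $\breve K$ and an equivariant surjection $S\otimes\widehat{\mathcal O}\to\mathcal L$, defined over $\mathrm{LT}^0$. The group $G^0$ acts trivially on $S$.*
3. *The integral Hodge–Tate map $\mathrm{Lie}\,\mathcal H\otimes\widehat{\mathcal O}^+(1)\to T_p\mathcal H\otimes\widehat{\mathcal O}^+$ induces an equivariant isomorphism of $\mathcal L(1)$ with $\omega\otimes\widehat{\mathcal O}\subset K^n\otimes_K\widehat{\mathcal O}$.*

Over $C$ we trivialize the Tate twist in point 3.

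Over $F$, the group $D^\times$ becomes isomorphic to $\mathbf G=\mathrm{Res}_{K/\mathbf Q_p}\mathrm{GL}_n$. So $\breve W=W\otimes F$ is a representation of $\mathbf G_F$. Write
$$\breve W\otimes_FL=\bigoplus V_\lambda\otimes\Theta .$$
Here $V_\lambda$ is the irreducible representation, of highest weight $\lambda_1\ge\dots\ge\lambda_n$, of the factor given by the inclusion $K\subset L$. The representation $\Theta$ is one of the other factors.

Put $\mathrm{Fil}^0=K^n\otimes\mathcal O$, $\mathrm{Fil}^1=\omega$ and $\mathrm{Fil}^2=0$. This induces a filtration on each $V_\lambda\otimes\mathcal O$, hence on $\mathcal E=\breve W\otimes_F\mathcal O$. We give $\mathcal E$ the trivial connection.

The following standard property is called isotriviality in [Va].

**Proposition 2.2.** *The space $\breve W$ has a Frobenius commuting with $G^0$, and there are isomorphisms*
$$\mathbb W\otimes\mathbb B_I[1/t]\cong\breve W\otimes_F\mathbb B_I[1/t]$$
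*compatible with $\varphi$, $G^0$ and $\mathcal G_L$. They identify $\mathbb W\otimes\mathbb B_{\rm dR}^+$ with $\mathrm{Fil}^0(\mathcal E\otimes\mathcal O\mathbb B_{\rm dR})^{\nabla=0}$.*

*Proof.* We use the description of $M$ in [SW2, Lectures 23–24]. The line $\omega$ defines a minuscule modification $\mathcal P$ of the trivial $\mathbf G$-bundle on the relative Fargues–Fontaine curve. The $D^\times$-torsor induced from $M$ parametrizes isomorphisms between $\mathcal P$ and the basic bundle $\mathcal P_b$. The automorphism group scheme of $\mathcal P_b$ is the base change of the algebraic group $D^\times$.

The vector bundle defined by $\mathbb W$ on the curve is therefore the pushout of $\mathrm{Isom}(\mathcal P_b,\mathcal P)$ along $W$. Away from $t=0$, the bundle $\mathcal P$ is trivial, and this pushout comes from an isocrystal with underlying space $\breve W$. This gives the isomorphisms.

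The two $\mathbb B_{\rm dR}^+$-lattices are compatible with tensor operations, so it suffices to compare them on the standard representation of each factor of $\mathbf G_L$. For the distinguished factor, both are $K^n\otimes\mathbb B^+_{\rm dR}+t^{-1}\omega$. For the other factors, both are the trivial lattice. ∎

## 3. Generalities on bounded cohomology

Fix a discrete, cocompact and torsion-free subgroup $\Gamma\subset G^0$. Such subgroups exist by the theorems of Borel–Harder and Selberg. The quotient $Y=\Gamma\backslash X$ is finite étale over $\Gamma\backslash\Omega$, so it is smooth and projective [Mu]. The map $X\to Y$ is a topological covering. Call an affinoid of $Y$ *split* if this covering is trivial over it.

By an *LB-space* we mean a countable inductive system $A=(A_u)$ of Banach spaces. Exactness refers to the underlying vector spaces $\varinjlim A_u$. Put
$$\ell^\infty(\Gamma,A)=\varinjlim\ell^\infty(\Gamma,A_u).$$

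**Lemma 3.1.** *The functor $\ell^\infty(\Gamma,-)$ preserves exact complexes of LB-spaces, and hence quasi-isomorphisms.*

*Proof.* Let $A'\to A\to A''$ be exact. An element of the kernel in $\ell^\infty(\Gamma,A)$ is a bounded family in some Banach space $Z=\ker(A_u\to A''_v)$.

Consider the Banach spaces of pairs $(z,a)\in Z\times A'_{u'}$ having the same image in $A_{v'}$. There are countably many of them, and their images cover $Z$. By Baire's theorem and the open mapping theorem, one of them maps openly onto $Z$. The family therefore has a bounded lift. ∎

Let $\mathcal K$ be a presheaf of bounded below complexes of LB-spaces on the split affinoids of $Y_L$, satisfying Čech descent. Choose a finite cover $(U_j)$ by split affinoids, pulled back from $\Gamma\backslash\Omega$, with intersections $U_J$. Define
$$R\Gamma_b(\mathcal K)=\mathrm{Tot}_J\ \ell^\infty\big(\Gamma,\mathcal K(U_J)\big).$$
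The Čech differential is that of the cover of $X$ by the lifts of the $U_j$.

By Lemma 3.1, a map that is a quasi-isomorphism on each $U_J$ induces a quasi-isomorphism on $R\Gamma_b$. The same lemma, applied to the double complex of two covers, shows that $R\Gamma_b$ does not depend on the cover.

We apply this in two situations.

* The presheaf $\mathcal K$ consists of the sections of a $\Gamma$-equivariant vector bundle or de Rham complex, over $L$ or over $C$.
* We are given one of the local systems or period sheaves $\mathcal F$ above, with $\mathbb B_{\rm dR}$ and $\mathcal O\mathbb B_{\rm dR}$ taken modulo a step of their filtration. We choose a hypercover $T_\bullet\to Y_C$ by strictly totally disconnected spaces and put $\mathcal K(U)=\mathcal F(U\times_YT_\bullet)$. This complex of LB-spaces computes $R\Gamma(U_C,\mathcal F)$. By Lemma 3.1, the choice of $T_\bullet$ does not matter.

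Suppose that $\mathcal F=\mathcal F^\circ[1/p]$, where $\mathcal F^\circ$ is a $\mathbf Z_p$-local system or a finite locally free $\widehat{\mathcal O}^+$-module on $Y_C$. The sections of $\mathcal F^\circ$ are unit balls, so
$$R\Gamma_b(X_C,\mathcal F)=R\Gamma(X_C,\mathcal F^\circ)[1/p].\tag{3.1}$$
In particular, $H^i_b(X_C,\mathbb W)=H^i_{\text{ét}}(X_C,\mathbb W)$.

## 4. A vanishing theorem on the Lubin–Tate tower

Choose an $\mathcal O_D^\times$-stable lattice $S^\circ\subset S$, and let $\mathcal L^+\subset\mathcal L$ be the image of $S^\circ\otimes\widehat{\mathcal O}^+$. This lattice is invariant under $G^0\times\mathcal O_D^\times$. Denote the corresponding norm by $\|\cdot\|$.

Let $\mathbf e$ be a generator of $\mathrm{Lie}\,\mathcal H$ over the deformation ring. A basis of $S^\circ$ maps to $\phi_0\mathbf e,\dots,\phi_d\mathbf e$, where the $\phi_j\in\mathcal O(\mathrm{LT}^0)$ are the Gross–Hopkins periods. Put
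$$\Phi=\max_j|\phi_j|=\|\mathbf e\|^{-1}.$$

**Lemma 4.1.** *For every $c\in|C^\times|$, the subset $\{\Phi\le c\}$ of $\mathrm{LT}^0_C$ is empty or is a Weierstrass domain in a closed ball.*

*Proof.* It suffices to show that its rank one points lie in a quasi-compact subset. Identify $\mathcal L$ with $\omega$ on $M_C$. For a vector $v$ in a fibre of $\omega\subset K^n\otimes\mathcal O$, let $|v|$ be its sup norm, and put
$$\nu(v)=\inf_{g\in G^0}|gv|.$$

Choose a quasi-compact $Z\subset M_C$ with $G^0Z=M_C$. There is $\delta>0$ such that $|\ell(v)|\ge\delta|\ell||v|$ over $Z$, for every $K$-linear form $\ell$. Every $g\in G^0$ has a row of norm at least $1$, so $\nu(v)\ge\delta|v|$ over $Z$. The norms $\|\cdot\|$ and $|\cdot|$ are comparable over $Z$. Since $\|\cdot\|$ and $\nu$ are invariant, we get $\|v\|\le c_1\nu(v)$ everywhere.

The function $|\mathbf e|$ is bounded, because the Hodge–Tate map is integral. Hence
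$$\Phi^{-1}\le c_2\,\nu(\mathbf e)/|\mathbf e| .$$

Suppose that $|\ell(\mathbf e)|\le|\varpi|^{nk}|\mathbf e|$ for a form $\ell$ of norm $1$, where $\varpi$ is a uniformizer of $K$. Change the basis of $\mathcal O_K^n$ so that $\ell$ is the first coordinate, and apply $\mathrm{diag}(\varpi^{-dk},\varpi^k,\dots,\varpi^k)$. This gives $\nu(\mathbf e)\le|\varpi|^k|\mathbf e|$. For large $k$ it contradicts $\Phi\le c$.

So the locus $\Phi\le c$ in $M_C$ maps to points of $\Omega_C$ at distance at least $|\varpi|^{nk}$ from all rational hyperplanes. These points lie in an affinoid [SS, §1]. The map $M\to\Omega$ is quasi-compact, which finishes the proof. ∎

Fix $r\geq1$. For $s\in\mathbf Z$, put
$$\mathcal U_s=\bigcup_{\varepsilon\in\mathbf Q_{>0}}\{\Phi^r\le|p|^{\varepsilon-s}\}\subset\mathrm{LT}^0_C .$$
By Lemma 4.1, these opens are Stein, partially proper and relatively compact. They exhaust $\mathrm{LT}^0_C$. They are empty for $s\ll0$, since the $\phi_j$ have no common zero.

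**Lemma 4.2.** *Let $U$ be a smooth Stein space of pure dimension $d$ over $C$. Then $H^i_c(U,\mathcal O^+/p)$ is almost zero for $i<d$.*

*Proof.* The space $U$ is an increasing union of partially proper opens $U'$, each contained in an affinoid $U''\subset U$. It suffices to show that each map $H_c^i(U',\mathcal O^+/p)\to H^i_c(U,\mathcal O^+/p)$ is almost zero.

Embed the target in an injective module $J$. By Theorem 1.1(1), applying $\mathrm{Hom}(-,J)$ gives the restriction map on $H^{2d-i}(-,\mathcal O^+/p\otimes J)$. This factors through
$$H^{2d-i}\big(R\Gamma(U'',\mathcal O^+/p)\otimes^L_{\mathcal O_C/p}J\big).$$
Since $2d-i>d$, this group is almost zero by Theorem 1.1(2). ∎

**Proposition 4.3.** *For every profinite set $\Sigma$ and every $i<d$, the group $H^i\big(M_C\times\Sigma,(\mathcal L^+)^{-r}\big)$ is killed by $p^3$.*

*Proof.* We work on the étale site of $Z=M_C\times\Sigma$. The group in question is the cohomology of $R\varprojlim_kR\Gamma(Z,(\mathcal L^+)^{-r}/p^k)$. The generator $\mathbf e^{-r}$ identifies $(\mathcal L^+)^{-r}$ with the sheaf of functions $f$ such that $|f|\Phi^r\le1$.

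Let $j_s$ be the inclusion in $Z$ of the preimage of $\mathcal U_s$, and put
$$\mathcal N=\sum_{s}p^s\,j_{s!}\mathcal O^+\subset\mathcal O .$$
For a point $x$, let $s(x)$ be the least $s$ such that $x$ lies over $\mathcal U_s$. The stalk of $\mathcal N$ at $x$ is $p^{s(x)}\mathcal O_x^+$, and
$$|p|^{2-s(x)}<\Phi(x)^r\le|p|^{-s(x)} .$$
Hence $p^2(\mathcal L^+)^{-r}\subset\mathcal N\subset(\mathcal L^+)^{-r}$. It therefore suffices to prove that $R\varprojlim_kR\Gamma(Z,\mathcal N/p^k)$ has almost zero cohomology in degrees $<d$.

Put $\mathcal N^s=\mathcal N\cap p^s\mathcal O^+$. Its stalk at $x$ is $p^{\max(s,s(x))}\mathcal O^+_x$. Thus $\mathcal N^s=\mathcal N$ for $s\ll0$, and
$$\mathcal N^s/\mathcal N^{s+1}\cong j_{s!}(\mathcal O^+/p).$$

This sheaf is pulled back from $\mathrm{LT}^0_C$ and is supported in a quasi-compact subset. Its cohomology is therefore a filtered colimit of groups $H^i_c(U,\mathcal O^+/p)$, where $U$ runs through finite étale covers of $\mathcal U_s$. By Lemma 4.2, these are almost zero for $i<d$. The same then holds for $H^i(Z,\mathcal N/\mathcal N^s)$, and for the derived limit over $s$.

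On each quasi-compact open of $Z$, the filtrations $(\mathcal N^s)$ and $(p^k\mathcal N)$ are cofinal. The two derived limits thus agree on these opens, hence on $Z$. ∎

*Proof of Theorem D.* The lattice $\mathcal L^+$ descends to a lattice of $\omega\otimes\widehat{\mathcal O}$ on $Y_C$. The map $M_C\to X_C$ is a torsor under an open subgroup $H\subset\mathcal O_D^\times$, and it trivializes $\mathbb W^\circ$. Its Čech nerve has terms $M_C\times H^k$.

By Proposition 4.3 and the descent spectral sequence, $H^i(X_C,\mathbb W^\circ\otimes(\mathcal L^+)^{-r})$ is killed by a power of $p$ for $i<d$. We conclude by (3.1). ∎

## 5. Bounded cohomology of homogeneous vector bundles

For $k\in\mathbf Z$ and a set of integers $A=\{x_1>\dots>x_d\}$, put
$$E(k,A)=\omega^k\otimes\mathcal Q_\mu,\qquad \mu_i=x_i-(n-i).$$
Here $\mathcal Q_\mu$ is the Schur functor of highest weight $\mu$ applied to $\mathcal Q$. These are the restrictions of the irreducible homogeneous bundles on $\mathbf P^d$.

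To a dominant weight $\lambda$ we attach the integers $h_a=\lambda_{n-a}+a$ for $0\le a\le d$, so that $h_0<\dots<h_d$. Put
$$E^a_\lambda=E\big(h_a,\{h_0,\dots,h_d\}\setminus\{h_a\}\big).$$
For example, $E^a_0$ is the bundle of $a$-forms.

The graded de Rham complex of $V_\lambda\otimes\mathcal O$ is the cochain complex of the abelian Lie algebra $\mathcal Hom(\omega,\mathcal Q)$ with coefficients in $\mathrm{gr}(V_\lambda\otimes\mathcal O)$. Kostant's theorem [Ko] gives
$$\mathrm{gr}^j\,\mathrm{DR}(V_\lambda\otimes\mathcal O)\simeq\begin{cases}E^a_\lambda[-a]&\text{if }j=h_a,\\0&\text{if }j\notin\{h_0,\dots,h_d\}.\end{cases}\tag{5.1}$$
These quasi-isomorphisms come from truncations, so they are equivariant.

**Proposition 5.1.** *For every $r\in\mathbf Z$,*
$$H^i_b(X_C,\mathbb W\otimes\omega^{-r}\otimes\widehat{\mathcal O})\cong\bigoplus_{(\lambda,\Theta)}\ \bigoplus_{a=0}^dH^{i-a}_b\big(X_C,E^a_\lambda\otimes\omega^{-r}\otimes\Theta\big).$$

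*Proof.* Apply Theorem 1.2 to $\mathrm{gr}^0$, twisted by $\omega^{-r}$, and then apply (5.1). This gives a chain of quasi-isomorphisms of complexes of LB-spaces, functorial in the split affinoid. By Lemma 3.1, it passes to $R\Gamma_b$. ∎

**Theorem 5.2.** *Let $k^+$ be the least integer greater than $k$ that is not in $A$. For every $\Theta$,*
$$H^j_b\big(X_C,E(k,A)\otimes\Theta\big)=0\qquad\text{for }j<\#\{x\in A:x>k^+\}.$$

*Proof.* There is a dominant weight $\lambda'$ whose attached set of integers is $A\cup\{k^+\}$. Put $a=\#\{x\in A:x<k^+\}$ and $r=k^+-k\ge1$. Then
$$E(k,A)=E^a_{\lambda'}\otimes\omega^{-r}.$$
Choose an algebraic representation $W'$ over $\mathbf Q_p$ having $V_{\lambda'}\otimes\Theta$ as a summand over $L$. By Proposition 5.1 and Theorem D for $W'$, the group vanishes when $a+j<d$. Finally, $d-a=\#\{x\in A:x>k^+\}$. ∎

**Corollary 5.3.** *For $i<n-s(W)$ and every $j$, the groups*
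$$H^i_b(X_C,\mathbb W\otimes\widehat{\mathcal O}),\qquad H^i_b(X_C,\mathrm{gr}^j\mathrm{DR}(\mathcal E)),\qquad H^i_b(X_C,\mathrm{DR}(\mathcal E))$$
*vanish. The last two also vanish over $L$.*

*Proof.* Apply Theorem 5.2 to $E^a_\lambda$. Let $u\geq0$ be maximal such that $h_{a+u}=h_a+u$. Then $u+1$ coordinates of $\lambda$ are equal, so $u\le s(W)-1$. We have $k^+=h_a+u+1$, so
$$H^{i-a}_b(X_C,E^a_\lambda\otimes\Theta)=0\quad\text{for } i<d-u .$$
This range contains all $i<n-s(W)$.

The statement over $C$ follows from (5.1), Proposition 5.1 with $r=0$, and the finiteness of the Hodge filtration. The groups over $L$ are direct summands of those over $C$, since $L$ is a topological direct summand of $C$. ∎

## 6. Relation with Hyodo–Kato cohomology

Since $Y$ is proper, we may choose the cover $(U_j)$ so that its members have split strict neighbourhoods. This gives dagger affinoids $U_J^\dagger$. Each cover by strict neighbourhoods computes $R\Gamma_b$. Passing to the colimit, we may compute $R\Gamma_b$ with the $U_J^\dagger$.

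Let $P$ be the complex of finitely supported Čech cochains, with values in $R\Gamma_{\rm HK}$, for the cover of $X_C$ by the lifts of the $U^\dagger_j$. The group $\Gamma$ permutes these lifts freely with finitely many orbits. By Theorem 1.3, $P$ is a perfect complex of $F[\Gamma]$-modules.

For an LB-space $A$ over $F$, put
$$Q(A)=P\otimes^L_{F[\Gamma]}\big(\breve W\otimes_F\ell^\infty(\Gamma,A)\big).$$
This is the Čech complex of $Y$ for $R\Gamma_{\rm HK}$, twisted by the $\Gamma$-module in parentheses.

**Proposition 6.1.** *There are natural isomorphisms*
$$R\Gamma_b(X_C,\mathrm{DR}(\mathcal E))\cong Q(C),\qquad R\Gamma_b(X_L,\mathrm{DR}(\mathcal E))\otimes_LC\cong Q(F)\otimes_FC,$$
$$R\Gamma_b(X_C,\mathbb W\otimes\mathbb B_I[1/t])\cong Q(R_I)^{N=0}.$$

*Proof.* Let $R$ be $C$, $L$ or $B_I[1/t]$. Let $\mathcal K$ be a complex of LB $R$-modules whose total cohomology is free of finite rank. We claim that the natural map
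$$\mathcal K\otimes^L_R\ell^\infty(\Gamma,R)\longrightarrow\ell^\infty(\Gamma,\mathcal K)$$
is a quasi-isomorphism. Indeed, a choice of cocycles gives a bounded quasi-isomorphism $\bigoplus_a R^{r_a}[-a]\to\mathcal K$. By Lemma 3.1 we may replace $\mathcal K$ with the source, for which the claim is clear.

On a lift of $U_J^\dagger$, we have $\mathcal E=\breve W\otimes\mathcal O$. By Proposition 2.2, we also have $\mathbb W\otimes\mathbb B_I[1/t]=\breve W\otimes\mathbb B_I[1/t]$. Theorem 1.3 shows that the claim applies to the corresponding complexes on $U_J^\dagger$, and expresses them functorially in terms of $R\Gamma_{\rm HK}$. Totalizing over $J$ gives the three isomorphisms. ∎

**Corollary 6.2.** *For every $I$ and every $i<n-s(W)$, we have $H^i_b(X_C,\mathbb W\otimes\mathbb B_I)=0$. In degree $n-s(W)$, this cohomology has no $t$-torsion.*

*Proof.* Write $i_0=n-s(W)$. By Corollary 5.3 and Proposition 6.1, $Q(C)$ has no cohomology below degree $i_0$.

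The field $F$ is discretely valued, and $C$ is an infinite-dimensional Banach space over $F$. So every $F$-Banach space $A$ of countable type is isomorphic to a direct summand of $C$. Hence $Q(A)$ has no cohomology below degree $i_0$. The ring $R_I$ is a union of such spaces, so the same holds for $Q(R_I)$. By Proposition 6.1,
$$H^i_b(X_C,\mathbb W\otimes\mathbb B_I)[1/t]=0\qquad(i<i_0).$$

On the other hand, $\mathbb B_I/t$ is a finite product of Frobenius twists of $\widehat{\mathcal O}$. Corollary 5.3 gives $H^i_b(X_C,\mathbb W\otimes\mathbb B_I/t)=0$ for $i<i_0$. So $t$ acts injectively on $H^i_b(X_C,\mathbb W\otimes\mathbb B_I)$ for $i\le i_0$. Both assertions follow. ∎

## 7. Étale cohomology below the middle degree

From now on, $I$ is a fundamental interval for $\varphi$. We choose it so that its only zero of $t$ is the point defined by $\theta$, which lies in its interior. Let $I'$ be the endpoint for which $\varphi-1:\mathbb B_I\to\mathbb B_{I'}$ is defined. We have exact sequences
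$$0\to\mathbf Q_p\to\mathbb B_I\xrightarrow{\varphi-1}\mathbb B_{I'}\to0,\qquad 0\to\mathbb B_I\to\mathbb B_I[1/t]\to\mathbb B_{\rm dR}/\mathbb B^+_{\rm dR}\to0.\tag{7.1}$$
For the first, see [FS, Proposition II.2.5]. Both are exact on sections over strictly totally disconnected spaces. By Lemma 3.1, they give long exact sequences in bounded cohomology.

*Proof of Theorem A.* By (3.1) and (7.1), there is an exact sequence
$$H^{i-1}_b(X_C,\mathbb W\otimes\mathbb B_{I'})\to H^i_{\text{ét}}(X_C,\mathbb W)\to H^i_b(X_C,\mathbb W\otimes\mathbb B_I).$$
The outer terms vanish for $i<n-s(W)$, by Corollary 6.2. ∎

*Proof of Corollary B.* The group $\Gamma$ acts freely and cocompactly on the Bruhat–Tits building, so its cohomology commutes with inverting $p$. The Hochschild–Serre spectral sequence and Theorem A give the vanishing for $i<d$ and the equality in degree $d$. The dual of $W$ is regular, so Poincaré duality on $Y$ gives the vanishing for $i>d$.

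The dimension in degree $d$ is therefore $|\chi(Y)|\dim W$. By [SS], $\chi(Y)$ is a positive multiple of the Euler characteristic of $\Gamma$, which is non-zero [Se]. ∎

## 8. Galois representations in the middle degree

Assume that $W$ is regular. The Galois action in Theorem 1.3 is smooth, and there are finitely many $U_J^\dagger$. After enlarging $L$, we may therefore assume that $\mathcal G_L$ acts trivially on $P$. Put
$$\mathbf D(A)=H^d(Q(A)),\qquad \mathbf D=\mathbf D(F).$$
The Frobenius of $P\otimes\breve W$ and the monodromy of $P$ define $\varphi$ and $N$ on $\mathbf D$. Let $\Lambda$ be the Banach convolution algebra of functions $\Gamma\to F$ that tend to zero at infinity.

**Lemma 8.1.** *There is a map $\mathcal P^d\to\mathcal P^{d+1}$ of finite projective $\Lambda$-modules such that, functorially in $A$,*
$$\mathbf D(A)=\ker\big(\mathcal P^d\otimes_\Lambda\ell^\infty(\Gamma,A)\to\mathcal P^{d+1}\otimes_\Lambda\ell^\infty(\Gamma,A)\big).$$
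*In particular, $\mathbf D$ is a Banach space, and the elements of $\mathbf D(A)$ are bounded families of coordinates in $A$.*

*Proof.* Since $P$ is perfect, we can write $Q(A)=\mathcal P^\bullet\otimes_\Lambda\ell^\infty(\Gamma,A)$ for a bounded complex $\mathcal P^\bullet$ of finite projective $\Lambda$-modules. Suppose that its first term lies in degree $i<d$.

As $H^i(Q(F))=0$, the first differential is injective on $\mathcal P^i\otimes_\Lambda\ell^\infty(\Gamma,F)$. The space $\ell^\infty(\Gamma,F)$ is the continuous dual of $\Lambda$. By Hahn–Banach, the $\Lambda$-linear transpose $(\mathcal P^{i+1})^\vee\to(\mathcal P^i)^\vee$ has dense image.

A dense submodule of a finite Banach module is the whole module: approximate a set of generators and sum a geometric series. So the transpose is split surjective. We may remove a contractible summand from $\mathcal P^\bullet$ and repeat, until the complex starts in degree $d$. ∎

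*Proof of Theorem C(1).* Take $H^d$, and then $\mathcal G_L$-invariants, in the second isomorphism of Proposition 6.1. ∎

Write $\mathbf D_L=\mathbf D\otimes_FL$. By Corollary 5.3, the groups $H^d_b(X_L,\mathrm{Fil}^j\mathrm{DR}(\mathcal E))$ inject into $\mathbf D_L$. They form its Hodge filtration, and $\mathrm{gr}^j\mathbf D_L$ injects into $H^d_b(X_L,\mathrm{gr}^j\mathrm{DR}(\mathcal E))$. By (5.1), the jumps are among the integers $h_a$.

**Lemma 8.2.** *The map*
$$\mathbf D_L\otimes_LB_{\rm dR}\longrightarrow H^d_b(X_C,\mathbb W\otimes\mathbb B_{\rm dR}/\mathbb B^+_{\rm dR})$$
*given by Theorem 1.2 has kernel $\mathrm{Fil}^0(\mathbf D_L\otimes_L B_{\rm dR})$.*

*Proof.* The map comes from filtered maps of complexes, so it kills $\mathrm{Fil}^0$.

Since $H^{d-1}_b(X_C,\mathbb W\otimes\widehat{\mathcal O})=0$, the groups $H^d_b(X_C,\mathbb W\otimes t^i\mathbb B_{\rm dR}^+/\mathbb B^+_{\rm dR})$ for $i<0$ inject into the target. It therefore suffices to prove that the maps on graded pieces are injective. Up to Tate twists, these are direct sums of the maps
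$$\mathrm{gr}^j\mathbf D_L\otimes_LC\longrightarrow H^d_b(X_C,\mathrm{gr}^j\mathrm{DR}(\mathcal E)).$$
They are injective because every finite-dimensional $L$-subspace of $C$ is a topological direct summand. ∎

*Proof of Theorem C(2).* The sequences (7.1), Corollary 6.2 and Proposition 6.1 give an exact sequence describing the whole middle cohomology:
$$0\to H^d_{\text{ét}}(X_C,\mathbb W)\to\mathbf D(R_I)^{N=0,\varphi=1}\to H^d_b(X_C,\mathbb W\otimes\mathbb B_{\rm dR}/\mathbb B^+_{\rm dR}).\tag{8.1}$$
Here the equation $\varphi=1$ is imposed over $I'$. We tensor with $V^\vee$ and take $\mathcal G_L$-invariants.

Let $x$ be an invariant element of the middle term. Its translates by the powers of $\varphi$ glue, and they all have the same pole order along $t=0$. So the coordinates of $x$, in the sense of Lemma 8.1, lie in $B[1/t][\log[p^\flat]]\otimes V^\vee$.

The group $\mathcal G_L$ acts coordinatewise. The coordinates therefore lie in the invariants, which form the finite-dimensional space $D_{\rm st}(V^\vee)$ [FF, Chapter 10]. Thus $x\in\mathbf D\otimes_FD_{\rm st}(V^\vee)$. The converse inclusion is clear, so the invariants of the middle term are
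$$\big(\mathbf D\otimes_FD_{\rm st}(V^\vee)\big)^{N=0,\varphi=1}=\mathrm{Hom}_{\varphi,N}(D_{\rm st}(V),\mathbf D).$$

By the last compatibility in Theorem 1.3, the right-hand map of (8.1) is given on these elements by the map of Lemma 8.2. It therefore kills $x$ exactly when
$$x\in\mathrm{Fil}^0\big(\mathbf D_L\otimes_LD_{\rm dR}(V^\vee)\big).$$
This says that the corresponding map $D_{\rm dR}(V)\to\mathbf D_L$ respects the filtrations. ∎

*Proof of Theorem C(3).* Our cover comes from $\Gamma\backslash\Omega$, so $e$ acts on $P$. By descent,
$$P\otimes^L_{F[\Gamma]}F^\Gamma=R\Gamma_{\rm HK}(X_C),$$
where $F^\Gamma$ is the space of all functions on $\Gamma$. This complex is the $F$-linear dual of the perfect complex $R\mathrm{Hom}_{F[\Gamma]}(P,F[\Gamma])$. The same description holds for de Rham cohomology after extending scalars to $C$.

By hypothesis, $R\mathrm{Hom}_{F[\Gamma]}(eP,F[\Gamma])$ thus has a single cohomology group. It is finitely generated over $\Gamma$, and it is the continuous dual $\pi$ of $eH^d_{\rm HK}(X_C)$. By Poincaré duality and [DN], it is a smooth representation of $G^0$. We obtain
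$$e\mathbf D=\mathrm{Hom}_\Gamma\big(\pi,\breve W\otimes_F\ell^\infty(\Gamma,F)\big).$$

Evaluation at $1\in\Gamma$ identifies the right side with the linear forms on $\pi\otimes\breve W^\vee$ that are bounded on every $\Gamma$-orbit. The subgroup $\Gamma$ is cocompact, and a compact subset of $G^0$ moves each vector within a bounded subset of a finite-dimensional space. So these are exactly the forms bounded on every $G^0$-orbit.

Since $\pi\otimes\breve W^\vee$ is finitely generated, they are the forms bounded on a finitely generated $\mathcal O_F[G^0]$-submodule that spans it. The completion with respect to this submodule is the universal unitary completion, which proves the claim. ∎
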